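# Interchanging Dirichlet and Neumann conditions, and the inequality $\mu_{d+1}<\lambda_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma'$ be a flat part of the boundary of an arbitrary bounded Lipschitz domain in $\mathbb R^d$, $d\ge2$. We prove that a Dirichlet condition on $\Gamma'$, with a Neumann condition elsewhere, gives a strictly smaller first eigenvalue than the opposite choice. Aldeghi and Rohleder proved this for convex planar domains with two acute corners, and conjectured that the angle condition is unnecessary. We obtain the same inequality when $\Gamma'$ lies on a convex obstacle, and we also extend their comparison theorem for non-complementary Dirichlet sets. As an application, we show that the $(d+1)$-st Neumann eigenvalue of every bounded Lipschitz domain is smaller than its first Dirichlet eigenvalue.

## 1. Introduction

Throughout, $d\ge2$, $n=d-1$, domains are connected and functions are real. For a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ with outer normal $\nu$, and a measurable set $\Gamma\subset\partial\Omega$, put
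$$
\lambda^\Gamma=\min\left\{\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2}:\ 0\neq u\in H^1(\Omega),\ u=0\text{ a.e. on }\Gamma\right\}.
$$
This is the lowest eigenvalue of $-\Delta$ with a Dirichlet condition on $\Gamma$ and a Neumann condition elsewhere. We write $0=\mu_1<\mu_2\le\cdots$ for the Neumann eigenvalues and $\lambda_1<\lambda_2\le\cdots$ for the Dirichlet eigenvalues.

### Previously known results

Aldeghi and Rohleder [2], extending [16], consider a convex, piecewise smooth planar domain, a boundary segment $\Gamma'$, and a disjoint boundary arc $\Gamma$. They assume that the interior angles at both end points of $\Gamma$ are less than $\pi/2$. They prove
$$
\lambda^{\Gamma'}<\lambda^\Gamma \tag{1}
$$
in two situations.

* The sets $\Gamma$ and $\Gamma'$ are complementary [2, Theorem 3.1]. At the end of their Section 3 they conjecture that the angle condition can then be dropped.
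* The function $(b\cdot\tau)(b\cdot\nu)$ is non-increasing along $\partial\Omega\setminus\Gamma$ [2, Theorem 3.3]. Here $b$ is the outer normal of $\Gamma'$ and $\tau$ is the positively oriented tangent.

Aldeghi [1] obtained the non-strict inequality for complementary sets on convex, piecewise smooth domains in $\mathbb R^d$. Her proof uses $H^2$-regularity, established there for angles at most $\pi/2$. In [3], (1) is proved for complementary arcs on certain simply connected planar domains with acute transition angles, whose normals lie in prescribed quadrants. For triangles, Chen, Gui and Yao [7] completed the proof of the ordering conjectured by Siudeja [20].

For pure boundary conditions, Payne [14] ($d=2$) and Levine and Weinberger [12] proved $\mu_{k+d}\le\lambda_k$ on convex domains. This is conjectured for all domains; see [5] and [13, Conjecture 3.2.42]. Without curvature assumptions, the following is known.

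* $\mu_{k+1}<\lambda_k$ always holds (Friedlander [11], Filonov [8]).
* $\mu_{k+2}<\lambda_k$ holds on simply connected planar domains (Rohleder [17, 18]).
* $\mu_3<\lambda_1$ holds for $d=2$ (Tang and Zhang [21]) and for $d\ge3$ (Filonov [10]).
* At least $c(e/2)^d$ Neumann eigenvalues are at most $\lambda_1$ (Filonov [9]). This settles the case $k=1$ for large $d$.

To my knowledge, the case $k=1$ was open in the intermediate dimensions, including $d=3$.

### New results

**Theorem A.** *Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, let $\Gamma'\subset\partial\Omega$ be measurable, and let $\Gamma=\partial\Omega\setminus\Gamma'$. Assume that either*

1. *$\Gamma'$ is contained in a hyperplane, or*
2. *$\Gamma'$ is contained in a compact convex set $K$ with $K\cap\Omega=\emptyset$.*

*Then $\lambda^{\Gamma'}<\lambda^\Gamma$.*

Part 1 proves the conjecture of [2]. It also removes the assumptions of convexity and piecewise smoothness, and holds in every dimension. There is no topological assumption, and $\Omega$ may cross the hyperplane.

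We write points as $(x,t)\in\mathbb R^n\times\mathbb R$. Call an open set $C\subset\mathbb R^n\times(0,\infty)$ a *container* if its sections $C_t=\{x:(x,t)\in C\}$ are convex and $C_t\subset C_y$ for $t\le y$.

**Theorem B.** *Let $\Omega$ be a bounded Lipschitz domain inside a container $C$. Let $\Gamma,\Gamma'\subset\partial\Omega$ be measurable. Assume that $\Gamma'\subset\{t=0\}$ and that $\Gamma$ contains almost all of $\partial\Omega\cap C$. Then $\lambda^{\Gamma'}\le\lambda^\Gamma$. The inequality is strict unless $\Omega=\omega\times(0,h)$ with $\omega$ convex and $\Gamma=\omega\times\{h\}$ up to a null set.*

*In particular, this conclusion holds, after a rigid motion, if $\Omega$ is convex, $\Gamma'$ lies in a supporting hyperplane with outer normal $b$, and*
$$
b\cdot\nu\ge0\quad\text{a.e. on }\partial\Omega\setminus\Gamma. \tag{2}
$$

The hypotheses of [2, Theorem 3.3] imply (2), as we check in Section 6. Thus Theorems A and B contain both main theorems of [2].

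**Theorem C.** *Let $\Omega\subset\mathbb R^d$ be a bounded domain for which $H^1(\Omega)\hookrightarrow L^2(\Omega)$ is compact, for instance a Lipschitz domain. Then*
$$
\mu_{d+1}<\lambda_1 .
$$

This is the case $k=1$ of the conjecture above, in every dimension. We make no claim for $k\ge2$. Nor do our results contain all the curved configurations of [3] or all the triangle comparisons of [7].

**Method.** The test function in [1, 2] is a derivative of an eigenfunction $u$, which is why those proofs need convexity and $H^2$-regularity. We integrate instead. On each section parallel to $\Gamma'$ we replace $u$ by a positive function $\varphi_t$ with $|\nabla\varphi_t|<\varphi_t$, constructed from the heat semigroup of the section. Our test function is $\int_0^y\varphi_t\,dt$.

We will scale the relevant eigenvalue to $1$, and we write
$$
Q_U(f)=\int_U\left(|\nabla f|^2-f^2\right).
$$

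## 2. An inequality on one section

Let $S$ be a closed connected Riemannian manifold with non-negative Ricci curvature, or a smooth convex body in $\mathbb R^n$. Let $P_\tau=e^{\tau\Delta}$ be its heat semigroup, with Neumann conditions in the second case. We use the Bakry–Émery gradient estimate
$$
|\nabla P_\tau v|\le P_\tau|\nabla v|,\qquad v\in C^\infty(S),\ \tau\ge0. \tag{3}
$$
See [4, Section 3.2] for closed manifolds and [15] for convex boundaries. The next proof adapts the semigroup interpolation technique of [4].

**Lemma 1.** *Let $0\le\psi\in H^1(S)$ and $\varepsilon>0$. There is $\varphi\in C^1(S)$ with $|\nabla\varphi|<\varphi$ and $\int_S\varphi^2\le\int_S\psi^2+\varepsilon$ such that*
$$
\int_S\left(2\psi\sqrt{\varphi^2-|\nabla\varphi|^2}-\varphi^2\right)\ge\int_S\left(\psi^2-|\nabla\psi|^2\right)-\varepsilon .
$$

*Proof.* Let $(e_i)$ be an orthonormal basis of (Neumann) eigenfunctions, $-\Delta e_i=\alpha_ie_i$, and write $\psi=\sum\psi_ie_i$. Define the finite sums
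$$
z_\tau=\sum_{\alpha_i<1}e^{\alpha_i\tau}(1-\alpha_i)\psi_ie_i,\qquad \chi=z_0,\qquad I=\sum_{\alpha_i<1}(1-\alpha_i)\psi_i^2 .
$$
Then $\partial_\tau z_\tau=-\Delta z_\tau$, $\int_S\psi\chi=I$, and
$$
\int_S(\psi^2-|\nabla\psi|^2)=\sum_i(1-\alpha_i)\psi_i^2\le I\le\int_S\psi^2 . \tag{4}
$$

Put $H_\tau=P_\tau(z_\tau^2)$ and $E_\tau=P_\tau(|\nabla z_\tau|^2)$. The function $z_\tau^2$ is smooth, and it satisfies the Neumann condition if there is a boundary. Hence
$$
\partial_\tau H_\tau=P_\tau\big(\Delta(z_\tau^2)-2z_\tau\Delta z_\tau\big)=2E_\tau .
$$
By (3) and the Cauchy–Schwarz inequality,
$$
|\nabla H_\tau|\le 2P_\tau\big(|z_\tau||\nabla z_\tau|\big)\le2\sqrt{H_\tau E_\tau}.
$$
If $\alpha$ is the largest eigenvalue below $1$, then $H_\tau$, $E_\tau$ and $\nabla H_\tau$ are $O(e^{2\alpha\tau})$ uniformly on $S$. Therefore
$$
F=\int_0^\infty2e^{-2\tau}H_\tau\,d\tau
$$
defines a non-negative $C^1$ function. Integration by parts gives
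$$
\int_0^\infty2e^{-2\tau}E_\tau\,d\tau=\int_0^\infty e^{-2\tau}\partial_\tau H_\tau\,d\tau=F-\chi^2\ge0 .
$$
A second application of Cauchy–Schwarz yields
$$
|\nabla F|^2\le4F(F-\chi^2). \tag{5}
$$
Since $P_\tau$ preserves integrals,
$$
\int_SF=\sum_{\alpha_i<1}(1-\alpha_i)^2\psi_i^2\int_0^\infty2e^{-2(1-\alpha_i)\tau}\,d\tau=I .
$$

Set $\varphi=(F+\varepsilon/|S|)^{1/2}$. By (5), $|\nabla\varphi|^2\le F-\chi^2$, so $\varphi^2-|\nabla\varphi|^2>\chi^2$. Also $\int_S\varphi^2=I+\varepsilon$. As $\psi\ge0$,
$$
\int_S\left(2\psi\sqrt{\varphi^2-|\nabla\varphi|^2}-\varphi^2\right)\ge2\int_S\psi\chi-I-\varepsilon=I-\varepsilon .
$$
Now apply (4). ∎

## 3. The test function

We treat two geometries at once. Each consists of a compact connected $n$-manifold $M$, metrics $g_t$ on $M$, and an open set $C\subset M\times(0,\infty)$ with sections $C_t$.

* **Flat model.** $M$ is a closed ball in $\mathbb R^n$, $g_t$ is Euclidean, and $C$ is a container whose sections lie in $M$.
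* **Exterior model.** $M=\partial K$ for a smooth convex body $K\subset\mathbb R^d$ with outer normal $\nu_K$. We identify $C=M\times(0,\infty)$ with $\mathbb R^d\setminus K$ through $(x,t)\mapsto x+t\nu_K(x)$. The metric of the parallel hypersurface is $g_t(v,v)=|v+t\,d\nu_K(v)|^2$. This hypersurface is convex, so its Ricci curvature is non-negative by the Gauss equation.

In both models the Euclidean metric is $dt^2+g_t$, and $g_t$ is non-decreasing in $t$. (In the exterior model this follows from $d\nu_K\ge0$.) Write $|\nabla'\varphi|_t$ for the length of the $g_t$-gradient of a function on $M$, and $\rho_t\,dx$ for the volume element of $g_t$. Then
$$
C_t\subset C_y,\qquad \rho_t\le\rho_y,\qquad|\nabla'\varphi|_y\le|\nabla'\varphi|_t\qquad(t\le y). \tag{6}
$$
Integrals over subsets of $C_t$ are taken with respect to $\rho_t\,dx$.

Let $\mathcal A_t=\{\varphi\in C^1(M):|\nabla'\varphi|_t<\varphi\text{ on }M\}$. This is an open subset of $C^1(M)$. Given $\psi\in L^2(C_t)$, define a continuous functional on $\mathcal A_t$ by
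$$
J_t(\varphi)=\int_{C_t}\left(2\psi\sqrt{\varphi^2-|\nabla'\varphi|_t^2}-\varphi^2\right).
$$

**Lemma 2.** *If $C_t\neq\emptyset$ and $0\le\psi\in H^1(C_t)$, then*
$$
\sup_{\mathcal A_t}J_t\ge\int_{C_t}\left(\psi^2-|\nabla'\psi|_t^2\right).
$$

*Proof.* In the exterior model this follows at once from Lemma 1.

In the flat model, exhaust $C_t$ by smooth convex bodies $S_1\subset S_2\subset\cdots$. Apply Lemma 1 on $S_j$ with $\varepsilon=1/j$ to obtain $\varphi_j$. As $S_j$ is convex, $\log\varphi_j$ is $1$-Lipschitz. It therefore extends to a $1$-Lipschitz function $w_j$ on $\mathbb R^n$.

The integrals $\int_{S_1}e^{2w_j}$ are bounded. By the Lipschitz bound, $e^{2w_j}\le L$ on $M$ with $L$ independent of $j$. The formula for $J_t$ makes sense for $e^{w_j}$, and
$$
J_t(e^{w_j})\ge\int_{S_j}(\psi^2-|\nabla'\psi|^2)-\frac1j-L\,|C_t\setminus S_j| .
$$
The right side tends to the claimed bound.

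Finally, let $w_{j,\eta}$ be the mollification of $w_j$ at scale $\eta\in(0,1)$. Then $\exp((1-\eta)w_{j,\eta})\in\mathcal A_t$. By dominated convergence, its $J_t$-value tends to $J_t(e^{w_j})$ as $\eta\to0$. ∎

**Proposition 3.** *In either model, let $U\subset C\cap\{t<h\}$ be open, with sections $U_t$. Let $0\le u\in H^1(C)$ vanish a.e. outside $U$. Let $V$ and $D$ be upper bounds for the volume and the intrinsic diameter of $(M,g_t)$, $0\le t\le h$. Put*
$$
a(t)=\int_{C_t}u(\cdot,t),\qquad m(t)=\int_{C_t\setminus U_t}1,\qquad R=\frac{e^{-2D}}{16V^2}\int_0^ha(t)^2m(t)\,dt .
$$
*If $Q_U(u)<R$, then there is a Lipschitz function $f\ge0$ on $M\times[0,h]$ with $f(\cdot,0)=0$ and $Q_U(f)<0$.*

*Proof.* Note that $\nabla u=0$ a.e. outside $U$. Fix $\varepsilon\in(0,\frac12)$ with $Q_U(u)+\varepsilon\int_Uu^2<R$.

*Step 1: a function on each section.* Let $T$ be the set of $t\in(0,h)$ for which $u(\cdot,t)\in H^1(C_t)$ and $a(t)>0$. For almost every $t\notin T$ we have $u(\cdot,t)=0$.

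For $t\in T$, take $\psi=u(\cdot,t)$ in $J_t$ and let $J_t^*=\sup_{\mathcal A_t}J_t$. Testing with the constant $a(t)/V$, and using $2\psi\varphi-\varphi^2\le\psi^2$, we get
$$
0<\frac{a(t)^2}{V}\le J_t^*\le\int_{C_t}u^2 . \tag{7}
$$

Fix a dense sequence $(\varphi^i)$ in $C^1(M)$. Then $J_t^*$ is the supremum of $J_t(\varphi^i)$ over those $i$ with $\varphi^i\in\mathcal A_t$, so it is measurable in $t$. Let $i(t)$ be the least index with $\varphi^i\in\mathcal A_t$ and $J_t(\varphi^i)\ge(1-\varepsilon)J_t^*$. This index is also measurable in $t$.

For $N\in\mathbb N$ put $T_N=\{t\in T:i(t)\le N\}$. Define $\varphi_t=\varphi^{i(t)}$ for $t\in T_N$, and $\varphi_t=0$ otherwise.

For $t\in T_N$, (7) gives
$$
\frac{a(t)^2}{2V}\le J_t(\varphi_t)\le2a(t)\max_M\varphi_t .
$$
Since $|\nabla'\log\varphi_t|_t<1$, it follows that $\min_M\varphi_t\ge e^{-D}a(t)/(4V)$. Together with Lemma 2 and (7), this gives
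$$
J_t(\varphi_t)+\int_{C_t\setminus U_t}\varphi_t^2\ \ge\ \int_{C_t}\big((1-\varepsilon)u^2-|\nabla'u|_t^2\big)+\frac{e^{-2D}}{16V^2}a(t)^2m(t). \tag{8}
$$

*Step 2: integration across the sections.* Let $\sigma_t=(\varphi_t^2-|\nabla'\varphi_t|_t^2)^{1/2}$ and define
$$
f(x,y)=\int_0^y\varphi_t(x)\,dt,\qquad G(x,y)=\int_0^y\sigma_t(x)\,dt .
$$
Only finitely many different functions $\varphi_t$ occur, so $f$ is Lipschitz. Clearly $f\ge0$ and $f(\cdot,0)=0$.

The vector $(\sigma_t,|\nabla'\varphi_t|_t)\in\mathbb R^2$ has length $\varphi_t$. The triangle inequality and (6) therefore give
$$
f^2\ge G^2+\left(\int_0^y|\nabla'\varphi_t|_t\,dt\right)^2\ge G^2+|\nabla'f|_y^2 .
$$
Since $|\nabla f|^2=\varphi_y^2+|\nabla'f|_y^2$ a.e., we obtain
$$
|\nabla f|^2-f^2\le\varphi_y^2-G^2. \tag{9}
$$

*Step 3: a lower bound for $\int_UG^2$.* Each fibre $\{t:(x,t)\in C\}$ is empty or a half-line $(\beta(x),\infty)$. On almost every non-empty fibre, $u$ is absolutely continuous and vanishes for $t\ge h$. Hence, for $\beta(x)<t<h$, (6) gives
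$$
u(x,t)\rho_t(x)\le\int_t^h|\partial_yu(x,y)|\,\rho_y(x)\,dy .
$$
Multiply by $2\sigma_t(x)$, integrate in $t$ and $x$, and use Fubini's theorem. Since $\partial_yu=0$ a.e. outside $U$,
$$
2\int_Cu\sigma\le2\int_UG\,|\partial_yu|\le\int_UG^2+\int_U|\partial_yu|^2 . \tag{10}
$$

*Step 4: conclusion.* By (9) and (10),
$$
\begin{aligned}
Q_U(f)&\le\int_U|\partial_yu|^2+\int_U\varphi^2-2\int_Cu\sigma\\
&=\int_U|\partial_yu|^2-\int_{T_N}\left(J_t(\varphi_t)+\int_{C_t\setminus U_t}\varphi_t^2\right)dt .
\end{aligned}
$$
Insert (8). As $N\to\infty$, the resulting upper bound tends, by dominated convergence, to
$$
Q_U(u)+\varepsilon\int_Uu^2-R<0 .
$$
So $Q_U(f)<0$ for large $N$. ∎

**Corollary 4.** *Let $\Omega\subset\mathbb R^d$ be a bounded open set and let $\Pi$ be an open half-space. Suppose that $0\le u\in H^1(\Pi)$ is non-zero, vanishes a.e. outside $\Omega$, and satisfies $Q_\Pi(u)\le0$. Then there is a Lipschitz function $f\ge0$ on $\mathbb R^d$, compactly supported in $\Pi$, with $Q_\Omega(f)<0$.*

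*Proof.* We may assume $\Pi=\{t>0\}$. Choose an open ball $B\subset\mathbb R^n$ and $h>0$ with $\overline\Omega\subset B\times(-h,h)$. Use the flat model with $M=\overline B$, $C=B\times(0,\infty)$ and $U=\Omega\cap\Pi$.

Then $m(t)>0$ for every $t$, so $R>0$ and Proposition 3 provides $f$. Extend $f$ by zero to $t<0$. For small $\eta>0$, the function $(f-\eta)_+$ still has $Q_\Omega<0$, and it vanishes near $\{t=0\}$. Multiply it by a non-negative cutoff in $C_c^\infty(B\times(-h,h))$ that equals $1$ on $\Omega$. ∎

## 4. Proofs of Theorems A and B

In each case, $\Gamma$ contains almost all of a non-empty relatively open subset of $\partial\Omega$. In Theorem A this is the part of $\partial\Omega$ off the hyperplane or off $K$. In Theorem B it is $\partial\Omega\cap C$, which meets every upward ray starting in $\Omega$.

Hence $\lambda^\Gamma>0$, and we may assume that $\Gamma'$ has positive measure, since otherwise $\lambda^{\Gamma'}=0$. We scale so that $\lambda^\Gamma=1$ and let $u$ be a corresponding eigenfunction, positive in $\Omega$. Thus $Q_\Omega(u)=0$. To prove (1), it suffices to find $f\in H^1(\Omega)$ vanishing on $\Gamma'$ with $Q_\Omega(f)<0$.

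Extend $u$ by zero. By the Gauss–Green formula, $u\in H^1(O)$ for every open set $O$ such that $\Gamma$ contains almost all of $\partial\Omega\cap O$.

We also need some one-dimensional facts. Let $h>0$, $q=\pi/(2h)$, and let $w\ge0$ be bounded and non-decreasing on $(0,h)$. Then
$$
\int_0^hw(t)\cos(2qt)\,dt=\int_0^{h/2}\big(w(t)-w(h-t)\big)\cos(2qt)\,dt\le0, \tag{11}
$$
with strict inequality if $w$ is strictly increasing. Next, if $0\le\beta<h$, $z\in H^1(\beta,h)$ and $z(h)=0$, then
$$
\int_\beta^hz'^2\ge\frac{\pi^2}{4(h-\beta)^2}\int_\beta^hz^2\ge q^2\int_\beta^hz^2 . \tag{12}
$$
Applying (12) on the superlevel sets of $w$ and integrating over the levels gives
$$
\int_0^hwz'^2\ge q^2\int_0^hwz^2\qquad\text{for }z\in H^1(0,h),\ z(h)=0. \tag{13}
$$

### Proof of Theorem A, part 1

Let $\Pi_\pm$ be the open half-spaces bounded by the hyperplane. Then $u\in H^1(\Pi_\pm)$ and $Q_{\Pi_+}(u)+Q_{\Pi_-}(u)=0$. So on at least one of them $u$ is non-zero and has $Q\le0$. Corollary 4 gives the required $f$. ∎

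### Proof of Theorem A, part 2

We use standard facts about convex bodies; see [19]. Let $r=\operatorname{dist}(\cdot,K)$ and $h=\max_{\overline\Omega}r$. The domain $\Omega$ is connected, its closure meets $K$, and $r$ has no local maximum outside $K$. Hence $r(\Omega)=(0,h)$, and $\Omega\subset Z:=\{0<r<h\}$.

We have $u\in H^1(\mathbb R^d\setminus K)$. Choose smooth convex bodies $K_j$ with $K\subset K_j\subset\{r\le1/j\}$.

*Case 1: $Z\not\subset\overline\Omega$.* Choose $p_1\in Z\setminus\overline\Omega$ and $p_2\in\Omega$ with $r(p_1)=r(p_2)=:t_0$. Choose $0<\delta<\min(t_0/2,h-t_0)$ so small that the closed balls $B_i=\overline B(p_i,4\delta)$ satisfy $B_1\cap\Omega=\emptyset$ and $B_2\subset\Omega$.

Consider the exterior model for $K_j$, with $U=\Omega\setminus K_j$ and $1/j<\delta$. We claim that $R$ has a positive lower bound independent of $j$.

The parallel hypersurfaces $\Sigma_{j,t}=\partial(K_j+\overline B(0,t))$, $0\le t\le h$, all lie inside one fixed sphere. Nearest-point projection maps this sphere onto each of them and is $1$-Lipschitz. So $V$ and $D$ can be chosen independently of $j$.

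Let $|t-t_0|<\delta$. Moving along the normal ray through $p_i$, we find $p_i'\in\Sigma_{j,t}$ with $|p_i'-p_i|<2\delta$. The body bounded by $\Sigma_{j,t}$ lies on one side of its tangent plane at $p_i'$. Since $t>\delta$, it also contains a ball of radius $\delta$ tangent at $p_i'$.

Consequently, each point of the tangent disc of radius $\delta$ about $p_i'$ is the orthogonal projection of a point of $\Sigma_{j,t}$ at depth at most $\delta$. That point belongs to $B_i$. Thus $\Sigma_{j,t}\cap B_i$ has area at least $v_n\delta^n$, where $v_n$ is the volume of the unit ball of $\mathbb R^n$. Therefore
$$
m(t)\ge v_n\delta^n,\qquad a(t)\ge v_n\delta^n\min_{B_2}u>0\qquad(|t-t_0|<\delta),
$$
which proves the claim.

On the other hand, $Q_{\Omega\setminus K_j}(u)\to Q_\Omega(u)=0$. So Proposition 3 applies for large $j$. The resulting $f$, extended by zero to $K_j$, vanishes on $\Gamma'$ and satisfies $Q_\Omega(f)<0$.

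*Case 2: $Z\subset\overline\Omega$.* A Lipschitz domain is the interior of its closure, so $\Omega=Z$. By Steiner's formula, the area $A(t)$ of $\{r=t\}$ is strictly increasing. The function $f=\sin(qr)$ vanishes on $\Gamma'$. By the coarea formula and (11),
$$
\int_\Omega(|\nabla f|^2-q^2f^2)=q^2\int_0^hA(t)\cos(2qt)\,dt<0 .
$$
Hence $\lambda^{\Gamma'}<q^2$.

The function $u$ vanishes wherever $\operatorname{dist}(\cdot,K_j)\ge h$. Applying (13) on the normal rays of $K_j$, with $w(t)=\rho_t(x)$, gives
$$
\int_{\Omega\setminus K_j}|\nabla u|^2\ge q^2\int_{\Omega\setminus K_j}u^2 .
$$
Letting $j\to\infty$, we obtain $\lambda^\Gamma\ge q^2>\lambda^{\Gamma'}$. ∎

### Proof of Theorem B

Intersecting $C$ with a large vertical cylinder, we may assume that its sections lie in a fixed ball. We have $u\in H^1(C)$. Since $\Gamma'\neq\emptyset$, the heights of the points of $\Omega$ fill an interval $(0,h)$.

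Use the flat model with $U=\Omega$. Then $a>0$ a.e. on $(0,h)$. If $m>0$ on a subset of $(0,h)$ of positive measure, then $R>0$, and Proposition 3 gives (1).

Otherwise the open set $C\cap\{t<h\}$ differs from $\Omega$ by a null set. It is then contained in $\overline\Omega$, and so equals $\Omega$. Testing with $\sin(qt)$ and using (11) with $w(t)=|C_t|$ gives $\lambda^{\Gamma'}\le q^2$.

The projection $\omega=\bigcup_{t<h}C_t$ of $\Omega$ is convex, and the fibre of $\Omega$ over $x\in\omega$ is $(\beta(x),h)$. Applying (12) on these fibres gives
$$
\int_\Omega|\nabla u|^2\ge\int_\Omega|\partial_tu|^2\ge\int_\Omega\frac{\pi^2u^2}{4(h-\beta(x))^2}\ge q^2\int_\Omega u^2 .
$$
Thus $\lambda^{\Gamma'}\le q^2\le\lambda^\Gamma$.

If $\lambda^{\Gamma'}=\lambda^\Gamma$, equality holds throughout the last display. Since $u>0$, we get $\beta=0$ a.e. So for $0<t<h$ the open convex set $C_t$ has full measure in $\omega$, and hence equals $\omega$. This shows $\Omega=\omega\times(0,h)$.

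Moreover $\nabla'u=0$ and equality holds in (12), so $u$ is a multiple of $\cos(qt)$. Its trace vanishes only on the top face, and $\omega\times\{h\}\subset\partial\Omega\cap C$. Hence $\Gamma=\omega\times\{h\}$ up to a null set.

For the last assertion, choose coordinates in which the supporting hyperplane is $\{t=0\}$ and $b=-e_d$. Then $C=\Omega+[0,\infty)e_d$ is a container. Each $p\in\partial\Omega\cap C$ has the form $p=p_0+se_d$ with $p_0\in\Omega$ and $s>0$. If $\nu(p)$ exists, convexity gives $(p-p_0)\cdot\nu(p)>0$, that is, $b\cdot\nu(p)<0$. By (2), almost every such $p$ belongs to $\Gamma$. ∎

## 5. Proof of Theorem C

Corollary 4 will give two test functions with disjoint supports for each direction. We then obtain orthogonality by a topological argument, in the tradition of Weinberger [22] and Bucur and Henrot [6].

Scale so that $\lambda_1=1$. Let $u\in H_0^1(\Omega)$ be the positive first eigenfunction, extended by zero. Call a function $f$ on $\mathbb R^d$ *good* if it is non-negative, Lipschitz, compactly supported, and $Q_\Omega(f)<0$. For good $f$, the function
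$$
\ell_f(\theta)=\min_{p\in\operatorname{supp}f}\theta\cdot p
$$
is continuous on $\mathbb S^{d-1}$.

*Step 1: two good functions separated in a given direction.* Fix $\theta\in\mathbb S^{d-1}$. Let $(c_-,c_+)$ be the range of $\theta\cdot p$ on $\Omega$. Testing the eigenvalue equation with $(\theta\cdot p-c_-)u$ gives
$$
\int_{c_-}^{c_+}Q_{\{\theta\cdot p>c\}}(u)\,dc=\int_\Omega(\theta\cdot p-c_-)(|\nabla u|^2-u^2)=-\int_\Omega u\,\theta\cdot\nabla u=0 .
$$
The integrand on the left is continuous in $c$, so it vanishes at some $c\in(c_-,c_+)$. Since $Q_\Omega(u)=0$, the function $u$ has $Q=0$ on both open half-spaces bounded by $\{\theta\cdot p=c\}$. It is non-zero on both.

Corollary 4 provides good functions $f^\pm$ supported in $\{\pm(\theta\cdot p-c)>0\}$. Thus
$$
\ell_{f^+}(\theta)+\ell_{f^-}(-\theta)>0 .
$$

*Step 2: a continuous family.* The last inequality persists for nearby directions. By compactness, there are good functions $f_1,\dots,f_N$ such that $\ell=\max_i\ell_{f_i}$ satisfies $\ell(\theta)+\ell(-\theta)>0$ for every $\theta$. Put
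$$
c(\theta)=\frac{\ell(\theta)-\ell(-\theta)}2,\qquad b_i(\theta)=\big(\ell_{f_i}(\theta)-c(\theta)\big)_+,\qquad F_\theta=\Big(\sum_ib_i(\theta)^2f_i^2\Big)^{1/2}.
$$
Since $\ell(\theta)>c(\theta)$, the numbers $b_i(\theta)$ do not all vanish. The function $F_\theta$ is Lipschitz, and $|\nabla F_\theta|^2\le\sum_ib_i(\theta)^2|\nabla f_i|^2$ a.e. Hence
$$
Q_\Omega(F_\theta)\le\sum_ib_i(\theta)^2Q_\Omega(f_i)<0 .
$$
In particular $\int_\Omega F_\theta>0$.

The support of $F_\theta$ lies in $\{\theta\cdot p>c(\theta)\}$. As $c$ is odd, $F_\theta$ and $F_{-\theta}$ have disjoint supports. Therefore
$$
v_\theta=\frac{F_\theta}{\int_\Omega F_\theta}-\frac{F_{-\theta}}{\int_\Omega F_{-\theta}}
$$
satisfies $\int_\Omega v_\theta=0$ and $Q_\Omega(v_\theta)<0$. The map $\theta\mapsto v_\theta\in L^2(\Omega)$ is continuous and odd.

*Step 3: orthogonality.* Let $w_1,w_2,\dots$ be orthonormal Neumann eigenfunctions for $\mu_1,\mu_2,\dots$, with $w_1$ constant. The map
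$$
\mathbb S^{d-1}\to\mathbb R^{d-1},\qquad\theta\mapsto\Big(\int_\Omega v_\theta w_j\Big)_{j=2}^{d}
$$
is continuous and odd. By the Borsuk–Ulam theorem it vanishes at some $\theta$. Then $v_\theta$ is orthogonal to $w_1,\dots,w_d$, and
$$
\mu_{d+1}\le\frac{\int_\Omega|\nabla v_\theta|^2}{\int_\Omega v_\theta^2}<1=\lambda_1 .\qquad∎
$$

## 6. Comparison and sharpness

**Theorem B contains [2, Theorem 3.3].** Under the hypotheses of that theorem, the exterior angles at the ends of $\Gamma$ add up to more than $\pi$. So the normal turns by less than $\pi$ along the remaining arc. Let $\vartheta$ be the signed angle from $b$ to $\nu$ on that arc. It is non-decreasing, it vanishes on $\Gamma'$, and $|\vartheta|<\pi$.

The function $(b\cdot\tau)(b\cdot\nu)=-\frac12\sin2\vartheta$ is assumed non-increasing, and it vanishes on $\Gamma'$. Hence $\vartheta\sin2\vartheta\ge0$. This forces $|\vartheta|\le\pi/2$, which is (2). The acute angles exclude the exceptional case of a rectangle.

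Condition (2) also holds for the quadrilaterals of [2, Example 3.7], to which the theorem of [2] does not apply.

**The constants are optimal.** Let $\Omega=\omega\times(0,h)$, $\Gamma'=\omega\times\{0\}$ and $q=\pi/(2h)$. Then $\lambda^{\Gamma'}=q^2$.

If $\Gamma$ is the top face, then $\lambda^\Gamma=q^2$, so the exception in Theorem B does occur. If $\Gamma=\partial\Omega\setminus\Gamma'$, then $\lambda^\Gamma=q^2+\lambda_1(\omega)$, and $\lambda^{\Gamma'}/\lambda^\Gamma\to1$ as $h\to0$. So Theorem A cannot be improved by a constant factor.

**Convexity of the obstacle is necessary in the plane.** Let $K$ be the closure of a smooth, non-convex Jordan domain. Choose a short arc $\Gamma'\subset\partial K$, parametrised by arclength $s$, on which the curvature is $-\kappa(s)<0$. Let $\Omega$ be the exterior layer of small width $h$ over $\Gamma'$, and let $\Gamma=\partial\Omega\setminus\Gamma'$.

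In normal coordinates the area element is $(1-\kappa(s)t)\,ds\,dt$, which decreases in $t$. So (13), after the substitution $t\mapsto h-t$, gives $\lambda^{\Gamma'}\ge q^2$.

Now take $v=\zeta(s)\cos(qt)$, where $\zeta\neq0$ is smooth and compactly supported in the arc. Then $v$ vanishes on $\Gamma$. Since $\int_0^ht\cos(2qt)\,dt=-1/(2q^2)$,
$$
\int_\Omega(|\nabla v|^2-q^2v^2)=-\frac12\int\kappa\zeta^2\,ds+O(h)<0
$$
for small $h$. Thus $\lambda^\Gamma<\lambda^{\Gamma'}$. Among smooth Jordan obstacles, the conclusion of Theorem A, part 2, therefore holds for all $\Omega$ exactly when $K$ is convex.
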